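\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem*{introthm}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{Strong asymptotic freeness for representations of unitary groups and outliers in tensor products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

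\begin{abstract}
The Perelomov--Popov matrices of irreducible representations of $U(N)$ are known to be asymptotically free. We prove the strong form of this statement: on smooth test functions, the averaged spectral measure of any self-adjoint polynomial in these matrices is within $O(N^{-2})$ of its free model. This precision resolves individual particles of a random irreducible component of a tensor product or a restriction. We show that frozen regions contain no stray particles, find the limit of the first row without regularity assumptions, and prove a Baik--Ben Arous--P\'ech\'e transition with exact multiplicities. The results also cover outer products of representations of symmetric groups.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Overview}

Let $\pi_1,\dots,\pi_d$ be irreducible representations of $U(N)$ with signatures $\lambda^1,\dots,\lambda^d$. Split their tensor product $V$ into irreducible components and pick one with probability proportional to its dimension. Its signature $\nu$ is a random configuration of particles $\nu_j-j+1$. When all coordinates are of order $N$, the empirical measure of the particles has a deterministic limit, the quantized free convolution of Bufetov and Gorin \cite{BG}. Behind this result are the \emph{Perelomov--Popov matrices}
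\[
X_i=\frac1N\sum_{a,b=1}^N e_{ab}\otimes\pi_i(e_{ba}).
\]
Their entries are non-commuting operators on $V$, and the normalized trace on $V$ plays the role of the expectation $\E$. As conjectured in \cite{BG} and proved by Collins, Novak and \'Sniady \cite{CNS}, every polynomial $P$ satisfies
\begin{equation}\label{eq:weak}
\E\tr P(X_1,\dots,X_d)-\tau P(x_1,\dots,x_d)\longrightarrow0,
\end{equation}
where the $x_i$ are free and $x_i$ has the same distribution as $X_i$. For symmetric groups the analogous Law of Large Numbers is due to Biane \cite{Bi}.

Relation \eqref{eq:weak} ignores any $o(N)$ particles. It does not say where the first row of $\nu$ ends, or whether a gap of the limit measure is really empty. For unitarily invariant random matrices such questions are answered by the \emph{strong} asymptotic freeness of Collins and Male \cite{CM}, which followed \cite{HT}, and by the outlier theorem of \cite{BBCF}. To our knowledge, the corresponding problem for representations has remained open. We solve it here.

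Our results on outliers are related to an idea of Bufetov and Zografos \cite{BZ}. One particle has mass of order $1/N$, so outliers should appear as atoms of the $1/N$ correction to the averaged empirical measure. This correction can be computed from exact operator identities, and its infinitesimal cumulants add under tensor products. In \cite{BZ} this is done for moments, and the atoms are found in examples. Moments alone cannot confirm or exclude a particle at a given place. We capture the correction for all smooth test functions and all polynomials $P$, and then show that its atoms are actual particles.

Our results are as follows.
\begin{itemize}
\item Theorem \ref{th:main} upgrades \eqref{eq:weak} to strong asymptotic freeness, with the optimal rate.
\item Theorem \ref{th:frozen} shows that gaps of the free model are exactly frozen.
\item Theorem \ref{th:outliers} gives the positions and multiplicities of outliers.
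\item Theorem \ref{th:row} gives the limit of the first row.
\end{itemize}
Section \ref{sec:prelim} fixes notation. Sections \ref{sec:conc} and \ref{sec:strong} prove Theorem \ref{th:main}, and Sections \ref{sec:frozen} and \ref{sec:outliers} deal with random signatures. We now describe the results for the scaling above.

\subsection*{Strong asymptotic freeness}

\begin{introthm}[Theorem \ref{th:main}]
There is an absolute constant $q$ with the following property. If all coordinates of the $\lambda^i$ are at most $KN$ in absolute value and $P$ is self-adjoint, then
\[
\bigl|\E\tr h(P(X_1,\dots,X_d))-\tau h(P(x_1,\dots,x_d))\bigr|\le C(P,K)\,N^{-2}\|h\|_{C^q}.
\]
\end{introthm}

In particular, the expected number of eigenvalues of $P(X)$ at a fixed distance from the spectrum of $P(x)$ is $O(1/N)$. Here the expected number means the number divided by $\dim V$. The operator norm itself does not behave freely, since $X_1+X_2$ always has the eigenvalue $(\lambda^1_1+\lambda^2_1)/N$.

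The full statement allows deterministic matrices as further variables, and any scale $\hbar$ in place of the factor $1/N$ in $X_i$. The error is then $O((\hbar+1/N)^2)$. Letting $N\to\infty$ with $\hbar$ fixed brings us to symmetric groups.

\subsection*{The first row and outliers}

Let $m_i$ be the limit distribution of $X_i$, and let $\omega_i$ be the subordination functions of $\mu=m_1\boxplus\dots\boxplus m_d$.

\begin{introthm}[Theorem \ref{th:row}]
If $\lambda^i_1/N\to\theta_i$ for every $i$, then in probability
\[
\nu_1/N\longrightarrow\inf\{x>\max\supp\mu:\ \omega_i(x)>\theta_i\text{ for all }i\}.
\]
\end{introthm}

More generally, Theorem \ref{th:outliers} says that the number of outliers of $\nu$ near a point $\rho\notin\supp\mu$ is the sum over $i$ of the numbers of outliers of $\lambda^i$ near $\omega_i(\rho)$. An outlier can be a particle in an empty region or a hole in a packed region. The theorem leaves out at most two exceptional points in each gap. Both results extend to restrictions to $U(M)$, and hence to lozenge tilings. Example \ref{ex:bbp} recovers the discrete transition found in \cite{BZ}.

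\subsection*{Earlier work and method}

Ahn \cite{Ahn} obtained Airy asymptotics at the edge of tensor products under further assumptions on the factors. Restrictions of a single representation form a determinantal process, which has been analyzed in \cite{Pe}, \cite{DM}. For Haar distributed matrices an $N^{-2}$ bound on smooth functions is due to Parraud \cite{Pa}. The link between outliers and infinitesimal freeness goes back to Shlyakhtenko \cite{Sh}, and counting eigenvalues between gaps goes back to Bai and Silverstein \cite{BaSi}.

The passage from resolvent estimates to spectra by linearization follows \cite{HT}. Approximate subordination is derived from unitary invariance as in \cite{PV}, \cite{Ka}, \cite{BBCF}. Our stability estimate is a form of the non-commutative Schwarz--Pick inequality, see \cite{Be}. Transferring a spectral gap from a group to a matrix algebra is also a known device, see \cite{GJL}.

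Two further ingredients are needed for representations. Derivatives of traces contain products of entries in the wrong order, and Lemma \ref{lem:order} controls them. To count particles we use a local Poincar\'e inequality for the random signature, Proposition \ref{prop:three}(c).

\section{Preliminaries}\label{sec:prelim}

Fix $N\ge1$ and $\hbar\in(0,1]$, and put
\[
\delta=\hbar+1/N.
\]
We write $e_{ab}$ for the matrix units and $\tr$ for the normalized trace of $M_N=M_N(\C)$. The Cauchy transform of a measure $\mu$ is $\int(z-u)^{-1}\mu(du)$.

\subsection*{Signatures}

Let $\nu$ be a signature of length $M\le N$. The integers $c_j=\nu_j-j+1$ are its \emph{particles}, and all other integers are \emph{holes}. We place the integer $c$ at the point $\hbar c$. Let $\nu^{+j}$ be obtained by adding $1$ to $\nu_j$. Then $\C^M\otimes V_\nu=\bigoplus_jV_{\nu^{+j}}$, where non-signatures are omitted.

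The Casimir operator $\sum\pi_\nu(e_{ab})\pi_\nu(e_{ba})$ is the scalar
\begin{equation}\label{eq:cas}
\sum_j\nu_j^2+\sum_{j<l}(\nu_j-\nu_l).
\end{equation}
The self-adjoint operator $X_\nu=\hbar\sum_{a,b\le M}e_{ab}\otimes\pi_\nu(e_{ba})$ commutes with the diagonal action of $U(M)$, and by \eqref{eq:cas} it equals $\hbar c_j$ on $V_{\nu^{+j}}$. Let $\mu_\nu$ be the measure with atoms at the points $\hbar c_j$ and weights
\[
w_j(\nu)=\frac{\dim V_{\nu^{+j}}}{N\dim V_\nu}=\frac1N\prod_{l\ne j}\frac{c_j-c_l+1}{c_j-c_l}.
\]
Its mass is $t=M/N$. Up to normalization and duality, it is the Perelomov--Popov measure of \cite{BG}. If $G_\nu$ is its Cauchy transform, partial fractions give
\begin{equation}\label{eq:F}
F_\nu(z):=\frac{N^{-1}+\hbar G_\nu(z)}{\delta}=\frac1{N\delta}\prod_{j=1}^M\frac{z-\hbar(c_j-1)}{z-\hbar c_j}.
\end{equation}
In particular,
\begin{equation}\label{eq:sign}
c\text{ is a particle of }\nu\iff F_\nu\bigl(\hbar(c-\tfrac12)\bigr)<0 .
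\end{equation}

For a Young diagram $\nu$ we also allow $N=\infty$, meaning the limit $N\to\infty$, $M/N\to t$. Then $\mu_\nu$ is $t$ times Kerov's transition measure, rescaled by $\hbar$. If $\nu$ has at most $\ell$ rows, the right side of \eqref{eq:F} becomes $t(z+\hbar\ell)^{-1}$ times the product over $j\le\ell$, and \eqref{eq:sign} remains true.

The largest atom of $\mu_\nu$ is at $\hbar\nu_1$, and it is never too light.

\begin{lemma}\label{lem:top}
If $t=1$, $K\ge1$ and $\supp\mu_\nu\subset[-K,K]$, then $w_1(\nu)\ge\delta/(5K)$.
\end{lemma}
\begin{proof}
All other atoms lie to the left of $\hbar(\nu_1-\frac12)$, within distance $2K$. So \eqref{eq:sign} gives $N^{-1}-2w_1+\hbar(1-w_1)/(2K)<0$.
\end{proof}

\subsection*{The matrix model}

\begin{definition}
A \emph{block} is an algebra with a trace $\E$, an action of $U(N)$, and a list of self-adjoint $N\times N$ matrices over it, of one of two types.
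\begin{itemize}
\item[(Q)] The algebra is $\End V_\lambda$ for a signature $\lambda$ of length $N$, with the normalized trace and the action by conjugation. The only matrix is $X_\lambda$.
\item[(C)] The algebra is $C(U(N))$, with the Haar integral and the action by left translations. The matrices are $v\mapsto vB_lv^*$ for some Hermitian $B_l\in M_N$.
\end{itemize}
\end{definition}

Given blocks with algebras $\A_1,\dots,\A_d$, put $\A=\bigotimes_i\A_i$, with the product trace $\E$. Let $X=(X_1,\dots,X_r)$ list all their matrices, as elements of $M_N\otimes\A$. The \emph{free model} $x=(x_1,\dots,x_r)$ is the same list inside the reduced free product of the spaces $(M_N\otimes\A_i,\E\tr)$, whose trace we call $\tau$.

When an extra factor $M_m$ is present, $\tr$, $\E$ and $\tau$ are applied entrywise. The symbol $\|\cdot\|_2$ is the $L^2$ norm for the product of all normalized traces.

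Let $\partial^i_{ab}$ be the derivation of $\A$ given by the infinitesimal action of $e_{ab}$ on $\A_i$. For both types of blocks,
\begin{equation}\label{eq:cov}
\partial^i_{ab}X_l=-[e_{ab},X_l]\quad\text{if $X_l$ is in block $i$},\qquad\partial^i_{ab}X_l=0\quad\text{otherwise}.
\end{equation}

\subsection*{Subordination}

We use two known results. First, let $y_1,\dots,y_d$ be self-adjoint and free over $M_m$. For $\beta\in M_m$ with $\im\beta>0$, put $\mathcal G_i(\beta)=\tau(\beta-y_i)^{-1}$ and $g^\circ=\tau(\beta-\sum y_i)^{-1}$. There are analytic functions $\omega_i^\circ$ of $\beta$ such that
\begin{equation}\label{eq:sub}
\im\omega_i^\circ\ge\im\beta,\qquad\mathcal G_i(\omega^\circ_i)=g^\circ,\qquad\sum_i\omega_i^\circ=\beta+(d-1)(g^\circ)^{-1}.
\end{equation}
For $d=2$ see \cite{BMS}, and the general case follows by induction.

Second, let $s$ be self-adjoint with Cauchy transform $G_s$, and let $p$ be a projection of trace $t$ which is free from $s$. Then $G(z)=\tau(p(z-psp)^{-1})$ equals $G_s(\Omega(z))$, where $\Omega(z)=z+(1-t)/G(z)$ and $\im z>0$; see \cite{NS}, \cite{BB}.

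Now take $s=\sum x_i$, where the $x_i$ are free with distributions $m_i$ and Cauchy transforms $G_i$. Define a measure $\mu=\boxplus_t(m_1,\dots,m_d)$ of mass $t$ by $\int h\,d\mu=\tau(p\,h(psp))$. The two results give analytic self-maps $\omega_i$ of the upper half-plane for which the Cauchy transform $G$ of $\mu$ satisfies
\begin{equation}\label{eq:subt}
G_i(\omega_i(z))=G(z),\qquad\sum_i\omega_i(z)=z+\frac{d-t}{G(z)}.
\end{equation}
With $H_i(\omega)=\mathcal G_i(\omega)^{-1}-\omega$, both \eqref{eq:sub} and \eqref{eq:subt} imply a system of the form
\begin{equation}\label{eq:fix}
t\,\omega_i=\beta+\sum_{j\ne i}H_j(\omega_j)+(1-t)H_i(\omega_i),\qquad i=1,\dots,d.
\end{equation}
In the first case $t=1$, and in the second $m=1$ and $\beta=z$.

\section{Concentration of traces}\label{sec:conc}

This section shows that traces of resolvents, which are elements of $\A$, are scalars up to $O(\delta)$.

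\begin{lemma}\label{lem:poincare}
For smooth $\xi\in\A$ one has $\|\xi-\E\xi\|_2^2\le N^{-1}\sum_{i,a,b}\|\partial^i_{ab}\xi\|_2^2$.
\end{lemma}
\begin{proof}
The space $L^2(\A)$ is a unitary representation of $U(N)^d$. Its invariant vectors are the scalars, by Schur's lemma in type (Q) and by transitivity in type (C). The sum on the right is the quadratic form of the sum of the $d$ Casimir operators. Finally, \eqref{eq:cas} is at least $N$ for every non-zero signature of length $N$.
\end{proof}

For $U\in M_N\otimes\A$, let $U^{[1]}$ and $U^{[2]}$ be its two natural copies in $M_N\otimes M_N\otimes\A$. Let $\mathsf S=\sum e_{ab}\otimes e_{ba}$ be the swap of the two matrix factors.

\begin{lemma}\label{lem:order}
\begin{enumerate}
\item For all $l,l'$ one has $\|[X_l^{[1]},X_{l'}^{[2]}]\|\le2\hbar\|X_l\|$.
\item For $U,W\in M_N\otimes\A$, define $Z\in M_N\otimes\A$ by $Z_{ba}=\sum_cU_{ca}W_{bc}$. Then
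\[
\|Z\|\le\|U\|\,\|W\|+N\,\|[U^{[1]},W^{[2]}]\|.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The commutator in the first part vanishes unless $l=l'$ and the block has type (Q). In that case $X_l^{[1]}$ commutes with the diagonal action on the first copy of $\C^N$ and $V_\lambda$. Hence it commutes with $X_l^{[2]}+\hbar\mathsf S$, which gives the bound.

For the second part, let $\mathrm{Tr}_1$ be the unnormalized trace over the first factor. It is a map of norm $N$. Comparing entries, we find $Z=\mathrm{Tr}_1(U^{[1]}W^{[2]}\mathsf S)$ and $WU=\mathrm{Tr}_1(W^{[2]}U^{[1]}\mathsf S)$.
\end{proof}

Fix Hermitian $A_0,\dots,A_r\in M_m$, and assume that all $A_l$ and $X_l$ have norm at most $K$. Put $Y_i=\sum A_l\otimes X_l$, the sum being over block $i$. For $\eta\in(0,1]$ we write $a\prec b$ if $a\le C\eta^{-q}b$, where $C=C(r,m,K)$ and $q$ is absolute.

By a \emph{resolvent} we mean an element $(\beta-\sum_{j\in J}Y_j)^{-1}$ with $J\subset\{1,\dots,d\}$, $\beta\in M_m$ and $\im\beta\ge\eta/2$. Its norm is at most $2/\eta$. Resolvents and the $Y_j$ are $m\times m$ matrices over $M_N\otimes\A$, and we call their entries \emph{elementary}.

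\begin{proposition}\label{prop:var}
If $S$ is a product of at most three elementary elements, then $\|\tr S-\E\tr S\|_2\prec\delta$.
\end{proposition}
\begin{proof}
Invertible operators satisfy $[A^{-1},B]=-A^{-1}[A,B]A^{-1}$. Apply this with two copies of $M_m\otimes M_N$ and use the first part of Lemma \ref{lem:order}. Taking entries, we get $\|[U^{[1]},W^{[2]}]\|\prec\hbar$ for elementary $U,W$. By the Leibniz rule the same holds for products of boundedly many elementary elements.

By \eqref{eq:cov}, $\partial^i_{ab}S$ is a sum of boundedly many terms $\pm Ue_{ab}W$, where $U,W$ are such products, possibly empty, and do not depend on $a,b$. For each term $\tr(Ue_{ab}W)=Z_{ba}/N$, and $\|Z\|\prec1+N\hbar=N\delta$ by Lemma \ref{lem:order}. Therefore
\[
\frac1N\sum_{a,b}\|\tr(Ue_{ab}W)\|_2^2=\frac1{N^2}\|Z\|_2^2\prec\delta^2 ,
\]
and Lemma \ref{lem:poincare} finishes the proof.
\end{proof}

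\section{Strong asymptotic freeness}\label{sec:strong}

We now turn to the main theorem.

\begin{theorem}\label{th:main}
There is an absolute constant $q$ with the following property. Let $P$ be a self-adjoint polynomial in $r$ non-commuting variables with coefficients in $M_m$, and assume that $\|X_l\|\le K$ for all $l$. Then for every $h\in C^q(\R)$,
\begin{align}
\|\E\tr h(P(X))-\tau h(P(x))\|&\le C\delta^2\|h\|_{C^q},\label{eq:mean}\\
\|\tr h(P(X))-\tau h(P(x))\|_2&\le C\delta\|h\|_{C^q},\label{eq:L2}
\end{align}
where $C$ depends only on $P$ and $K$.
\end{theorem}

We begin with the stability of the system \eqref{eq:fix}. Here $H_j$ is built from any self-adjoint element $y_j$ of norm at most $K$.

\begin{lemma}\label{lem:stab}
Let $0\le k_{ij}\le K$, $\|\beta\|\le K$ and $\im\beta\ge\eta$. Suppose that $\omega_i,\omega_i^\circ\in M_m$ have positive imaginary parts and
\[
\omega_i^\circ=\beta+\sum_jk_{ij}H_j(\omega_j^\circ),\qquad\omega_i=\beta+\sum_jk_{ij}H_j(\omega_j)+\mathcal E_i,
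\]
where $\mathcal E:=\max_i\|\mathcal E_i\|\le\eta/2$. Then $\|\omega_i-\omega_i^\circ\|\prec\mathcal E$. In particular, the exact system has at most one solution with positive imaginary parts.
\end{lemma}
\begin{proof}
Let $y_j$ act on $\C^m\otimes L^2(\tau)$ and split $L^2(\tau)=\C1\oplus1^\perp$. The Schur complement formula gives
\[
H_j(\omega)=-a-T^*R(\omega)T,\qquad R(\omega)=(\omega\otimes1-y')^{-1},
\]
with $a,y'$ self-adjoint and $\|a\|,\|T\|\le K$. Hence
\begin{gather*}
\im H_j(\omega)=T^*R(\im\omega)R^*T=T^*R^*(\im\omega)RT\ge0,\\
H_j(\omega)-H_j(\omega')=T^*R(\omega)(\omega-\omega')R(\omega')T.
\end{gather*}
It follows that $\im\omega_i,\im\omega_i^\circ\ge\eta/2$ and $\|\omega_i\|,\|\omega_i^\circ\|\le C/\eta$. Put
\[
D=\max_i\|(\im\omega_i)^{-1/2}(\omega_i-\omega_i^\circ)(\im\omega_i^\circ)^{-1/2}\|.
\]
The two identities above show that for $u,v\in\C^m$,
\[
|\langle u,(H_j(\omega_j)-H_j(\omega_j^\circ))v\rangle|\le D\,\langle u,\im H_j(\omega_j)u\rangle^{1/2}\langle v,\im H_j(\omega^\circ_j)v\rangle^{1/2}.
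\]
The two systems give
\[
\sum_jk_{ij}\im H_j(\omega_j)\le\im\omega_i,\qquad\sum_jk_{ij}\im H_j(\omega^\circ_j)\le\im\omega_i^\circ-\eta\le(1-\eta^2/C)\im\omega_i^\circ.
\]
Subtracting the systems and applying the Cauchy--Schwarz inequality to the sum over $j$, we obtain $D\le D(1-\eta^2/C)^{1/2}+2\mathcal E/\eta$. Thus $D\prec\mathcal E$.
\end{proof}

\begin{proposition}\label{prop:res}
Let $|z|\le K$, $\im z=\eta\in(0,1]$ and $\beta=z-A_0$. Put $\mathbf G=(\beta-\sum Y_i)^{-1}$ and $g=\E\tr\mathbf G$. Let $g^\circ$ be the corresponding quantity in the free model. Then $\|g-g^\circ\|\prec\delta^2$.
\end{proposition}
\begin{proof}
Since $\|g\|,\|g^\circ\|\le1/\eta$, we may assume that $\delta\le c\eta^q$ for a convenient small $c$ and large $q$.

\emph{An exact identity.} Fix $i$ and put $Y_i'=\sum_{j\ne i}Y_j$. Let $\E^i$ be the partial trace over all $\A_j$ with $j\ne i$. It annihilates $\sum_{j\ne i}\partial^j_{ab}\mathbf G=-\mathbf G[e_{ab},Y_i']\mathbf G$. Taking the $(a,c)$ entry in $M_N$ and summing over $a$, we get
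\[
\E^i\bigl[\tr(\mathbf G)\,Y_i'\mathbf G\bigr]=\E^i\bigl[\tr(\mathbf GY_i')\,\mathbf G\bigr].
\]
No entries have been reordered here. Introduce
\[
f_i=\E\tr(\mathbf GY_i'),\qquad\xi=\tr\mathbf G-g,\qquad\zeta=\tr(\mathbf GY_i')-f_i,\qquad\widehat{\mathbf G}=\E^i\mathbf G.
\]
We have $-\im\mathbf G=\eta\mathbf G^*\mathbf G\ge c\eta$, so $\|g^{-1}\|,\|\widehat{\mathbf G}^{-1}\|\prec1$. Since $Y_i'\mathbf G=(\beta-Y_i)\mathbf G-1$, the identity becomes
\begin{equation}\label{eq:approx}
(\omega_i-Y_i)\widehat{\mathbf G}=1+\Delta,\qquad\omega_i:=\beta-g^{-1}f_i,\qquad\Delta:=g^{-1}\E^i[\zeta\mathbf G-\xi Y_i'\mathbf G].
\end{equation}
By Proposition \ref{prop:var}, $\|\xi\|_2,\|\zeta\|_2,\|\Delta\|_2\prec\delta$. Also $\sum_if_i=(d-1)(g\beta-1)$, so
\begin{equation}\label{eq:sum}
\sum_i\omega_i=\beta+(d-1)g^{-1}.
\end{equation}

\emph{The imaginary part.} The Kadison--Schwarz inequality gives $-\im\widehat{\mathbf G}\ge\eta\widehat{\mathbf G}^*\widehat{\mathbf G}$, that is, $\im\widehat{\mathbf G}^{-1}\ge\eta$. Apply $\E\tr$ to the equality $\omega_i=Y_i+\widehat{\mathbf G}^{-1}+\Delta\widehat{\mathbf G}^{-1}$. The last term contributes $\prec\delta$, so $\im\omega_i\ge\eta/2$. Thus $R=(\omega_i-Y_i)^{-1}$ is a resolvent.

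\emph{The error is of second order.} By \eqref{eq:approx},
\[
g-\mathcal G_i(\omega_i)=\E\tr\bigl(Rg^{-1}\zeta\mathbf G\bigr)-\E\tr\bigl(Rg^{-1}\xi Y_i'\mathbf G\bigr).
\]
Expand the right side in $M_m$-entries. We get a combination, with coefficients $\prec1$, of terms $\E\tr(U\phi W)$. Here $\phi\in\A$ is an entry of $\xi$ or $\zeta$, and $WU$ is a product of at most three elementary elements. Since $\E\tr$ is a trace and $\E\phi=0$,
\[
|\E\tr(U\phi W)|=|\E[\phi\,\tr(WU)]|\le\|\phi\|_2\,\|\tr(WU)-\E\tr(WU)\|_2\prec\delta^2.
\]
So $\|g-\mathcal G_i(\omega_i)\|\prec\delta^2$. Both matrices have inverses of norm $\prec1$, and hence $\|g^{-1}-\omega_i-H_i(\omega_i)\|\prec\delta^2$.

Now \eqref{eq:sum} reads $\omega_i=\beta+\sum_{j\ne i}(g^{-1}-\omega_j)$. Therefore the $\omega_i$ solve \eqref{eq:fix}, with $t=1$, up to errors $\prec\delta^2$. Lemma \ref{lem:stab} gives $\|\omega_i-\omega_i^\circ\|\prec\delta^2$, and the claim follows from $g^\circ=\mathcal G_i(\omega_i^\circ)$.
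\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We use the following standard fact. Let $\Lambda$ be a bounded linear map from $C[-B,B]$ to a Banach space. Suppose that $\|\Lambda((z-\cdot)^{-1})\|\le a|\im z|^{-q}$ whenever $|\mathrm{Re}\,z|\le B+1$ and $0<|\im z|\le1$. Then
\begin{equation}\label{eq:HS}
\|\Lambda(h)\|\le C(B,q)\,a\,\|h\|_{C^{q+1}}.
\end{equation}
Indeed, multiply $\sum_{k\le q}h^{(k)}(u)(\mathrm iv)^k/k!$ by smooth cutoffs in $u$ and $v$. The resulting extension $\tilde h$ satisfies $|\bar\partial\tilde h|\le C\|h\|_{C^{q+1}}|v|^q$ if the cutoff in $u$ is applied to $h$ first. The Cauchy--Pompeiu formula then gives \eqref{eq:HS}.

For affine $P=A_0+\sum A_l\otimes X_l$, the theorem follows from \eqref{eq:HS} and Propositions \ref{prop:var} and \ref{prop:res}, with $K$ enlarged. The lower half-plane is handled by taking adjoints. The constants depend on the $A_l$ only through their size and norms.

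A general $P$ can be written as $u(1-Q)^{-1}v$, where $u,v$ are constant matrices and $Q$ is affine and strictly block upper triangular. For a monomial, put its variables on the superdiagonal of $Q$. For a sum of monomials, take direct sums. By the Schur complement formula, $(z-P)^{-1}$ is a corner of the inverse of
\[
T=\begin{pmatrix}z&-u\\-v&1-Q\end{pmatrix}.
\]
For bounded $z$ with $|\im z|=\eta\le1$, we have $\|T^{-1}\|\le C/\eta$ both for $X$ and for $x$. The affine self-adjoint polynomial $L=\left(\begin{smallmatrix}0&T\\T^*&0\end{smallmatrix}\right)$ therefore has no spectrum in $(-\eta/C,\eta/C)$ in either model.

Choose a smooth $h_\eta$ which equals $1/u$ outside this interval and satisfies $\|h_\eta\|_{C^k}\le C_k\eta^{-k-1}$. Then $T^{-1}$ is a block of $h_\eta(L)$. The affine case gives \eqref{eq:mean} and \eqref{eq:L2} for $h=(z-\cdot)^{-1}$, with an absolute power of $1/\eta$ in place of $\|h\|_{C^q}$. A second application of \eqref{eq:HS} completes the proof.
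\end{proof}

\begin{corollary}\label{cor:strong}
Let $P$ be self-adjoint with scalar coefficients. For every $\eps>0$,
\[
N\,\E\tr\mathbf 1\{\dist(P(X),\spec P(x))\ge\eps\}\le C(P,K,\eps)\,N\delta^2.
\]
For $\hbar=O(1/N)$ the right side is $O(1/N)$.
\end{corollary}
\begin{proof}
Apply \eqref{eq:mean} to a smooth $h\ge0$ which vanishes on $\spec P(x)$ and equals $1$ at distance at least $\eps$ from it.
\end{proof}

Suppose that all blocks have type (Q) and that each $\mu_{\lambda^i}$ converges weakly, with Hausdorff convergence of its support to the support of the limit. Strong convergence is preserved by reduced free products \cite{Sk}. So for large $N$ the corollary also holds with $x$ replaced by the limiting free family.

\begin{remark}
For $\hbar=1/N$, estimate \eqref{eq:mean} says that the whole $1/N$ correction comes from the free model. If the moments of each $X_i$ have a two-term expansion in $1/N$, then the $X_i$ are asymptotically infinitesimally free. This is the matrix counterpart of the additivity of infinitesimal quantized cumulants in \cite{BZ}.
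\end{remark}

\begin{remark}
The rate $N^{-2}$ cannot be improved. Let $X,X'$ be centered matrices from two different blocks, with variances $v,v'$. By invariance, $\E X_{ab}X_{cd}=\frac{Nv}{N^2-1}(\mathbf 1_{a=d,\,b=c}-\frac1N\mathbf 1_{a=b,\,c=d})$. This gives $\E\tr(XX'XX')=-vv'/(N^2-1)$, while the free value is $0$.
\end{remark}

\section{Frozen regions}\label{sec:frozen}

From now on we study random signatures. Restrict $V=V_{\lambda^1}\otimes\dots\otimes V_{\lambda^d}$ from $U(N)$ to $U(M)$, and put $t=M/N$. Let $\nu$ be the signature of an irreducible component chosen with probability proportional to its dimension. The case $t=1$ is a tensor product. The case $d=1$ is the $M$-th row of a uniformly random Gelfand--Tsetlin pattern with top row $\lambda^1$.

For Young diagrams $\lambda^i$ with $n$ boxes in total, we again allow the limit $N=\infty$. For $t=1$, the diagram $\nu$ is then a dimension-weighted component of the outer product of the irreducible representations of symmetric groups labelled by the $\lambda^i$. For $t<1$, one also takes a uniform standard tableau of that shape and keeps its first $\mathrm{Binomial}(n,t)$ entries. This follows from the leading asymptotics of $s_{\kappa/\nu}(1^N)$.

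We always assume that
\begin{equation}\label{eq:bounded}
\supp\mu_{\lambda^i}\subset[-K,K],\qquad t\ge1/K.
\end{equation}
The first condition holds for signatures of size $O(N)$ with $\hbar=1/N$. It also holds, for any $N$, for diagrams with at most $K/\hbar$ rows and columns. Constants may depend on $d$ and $K$. Put
\[
\mu^\boxplus=\boxplus_t(\mu_{\lambda^1},\dots,\mu_{\lambda^d}),\qquad F^\boxplus=(N^{-1}+\hbar G^\boxplus)/\delta,
\]
where $G^\boxplus$ is the Cauchy transform of $\mu^\boxplus$. Both $\mu_\nu$ and $\mu^\boxplus$ live on $[-dK,dK]$.

\begin{proposition}\label{prop:three}
For $N\le\infty$, every $h\in C^q(\R)$ and every real function $f$ on signatures:
\begin{itemize}
\item[(a)] $\bigl|\E\int h\,d\mu_\nu-\int h\,d\mu^\boxplus\bigr|\le C\delta^2\|h\|_{C^q}$;
\item[(b)] $\bigl\|\int h\,d\mu_\nu-\int h\,d\mu^\boxplus\bigr\|_2\le C\delta\|h\|_{C^q}$;
\item[(c)] $\Var f(\nu)\le4dK^2\hbar^{-2}\,\E\sum_jw_j(\nu)\bigl(f(\nu^{+j})-f(\nu)\bigr)^2$.
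\end{itemize}
\end{proposition}
\begin{proof}
The constants do not depend on $N$, so it suffices to treat $N<\infty$. Let $X_i=X_{\lambda^i}$, let $\Sigma=\sum X_i$, and let $p$ project $\C^N$ onto $\C^M$. On $\C^M\otimes V$, the operator $p\Sigma p$ is the Perelomov--Popov matrix of the restriction of $V$. So $\tr h(p\Sigma p)$ acts on each copy of $V_\nu$ as the scalar $\int h\,d\mu_\nu+(1-t)h(0)$.

Replacing $p$ by $vpv^*$, with $v\in U(N)$, conjugates $\tr h(p\Sigma p)$ by the action of $v$ on $V$. We may therefore regard $p$ as a block of type (C). Then (a) and (b) follow from Theorem \ref{th:main}.

For (c), let $f$ also denote the operator on $V$ which equals $f(\kappa)$ on the $\kappa$-isotypic component for $U(M)$. Define $\hat f$ on $\C^N\otimes V$ in the same way, using the diagonal action of $U(M)$. Each $X_i$ commutes with this action, and hence with $\hat f$. Therefore
\[
\frac{\hbar^2}N\sum_{a,b}\|\partial^i_{ab}f\|_2^2=\|[X_i,1\otimes f]\|_2^2=\|[X_i,1\otimes f-\hat f]\|_2^2\le4K^2\|1\otimes f-\hat f\|_2^2 .
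\]
The operator $1\otimes f-\hat f$ vanishes on $\C^{N-M}\otimes V$. On $V_{\nu^{+j}}\subset\C^M\otimes V_\nu$ it equals $f(\nu)-f(\nu^{+j})$. Its squared norm is thus the expectation in (c), and Lemma \ref{lem:poincare} applies.
\end{proof}

\begin{theorem}\label{th:frozen}
For every $\eps>0$, the following holds with probability at least $1-C(\eps)\delta$. Whenever $c$ is an integer and $x=\hbar(c-\frac12)$ satisfies
\[
\dist(x,\supp\mu^\boxplus)\ge\eps,\qquad|F^\boxplus(x)|\ge\eps,
\]
the site $c$ is a particle of $\nu$ if $F^\boxplus(x)<0$, and a hole if $F^\boxplus(x)>0$.
\end{theorem}
\begin{proof}
Take a smooth $\chi:\R\to[0,1]$ which vanishes within distance $\eps/4$ of $\supp\mu^\boxplus$ and equals $1$ at distance at least $\eps/2$. Put $\mathcal M=\int\chi\,d\mu_\nu$. By (a), $\E\mathcal M\le C\delta^2$. So $\mathcal M\le\eps\delta/4$ outside an event of probability $C\delta$.

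For $x$ at distance at least $\eps$ from $\supp\mu^\boxplus$, consider
\[
\int\frac{1-\chi(u)}{x-u}\,\mu_\nu(du)-G^\boxplus(x)=\int\frac{1-\chi(u)}{x-u}\,(\mu_\nu-\mu^\boxplus)(du).
\]
This quantity is $C\eps^{-2}$-Lipschitz in $x$ and tends to $0$ uniformly as $|x|\to\infty$. Apply (b) on a finite net. Outside an event of probability $C\delta^2$, the quantity is at most $\eps/4$ in absolute value for all such $x$.

A point $x=\hbar(c-\frac12)$ is at distance at least $\hbar/2$ from every atom of $\mu_\nu$. Outside the two events we therefore have
\[
|F_\nu(x)-F^\boxplus(x)|\le\frac\hbar\delta\Bigl(\frac\eps4+\frac{2\mathcal M}\hbar\Bigr)<\eps,
\]
and \eqref{eq:sign} gives the claim.
\end{proof}

\section{Outliers and the first row}\label{sec:outliers}

Here we consider sequences of models satisfying \eqref{eq:bounded} along which
\begin{equation}\label{eq:seq}
\delta\to0,\qquad t\to t_\infty,\qquad\frac1{N\delta}\to\sigma\in[0,1],\qquad\mu_{\lambda^i}\to m_i\text{ weakly}.
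\end{equation}
Let $\mu=\boxplus_{t_\infty}(m_1,\dots,m_d)$, with $G,G_i,\omega_i$ as in \eqref{eq:subt}, and put $F=\sigma+(1-\sigma)G$. Then $\mu^\boxplus\to\mu$, and by Proposition \ref{prop:three}(b), $\mu_\nu\to\mu$ in probability.

\subsection*{Gaps of the free model}

\begin{lemma}\label{lem:gap}
\begin{enumerate}
\item Let $\rho\in\R\setminus\supp\mu$ and $G(\rho)\ne0$. Then each $\omega_i$ extends analytically to a neighborhood of $\rho$, is real on $\R$ there, and satisfies $\omega_i'(\rho)>0$ and $\omega_i(\rho)\notin\supp m_i$.
\item Conversely, suppose that real numbers $\theta_i\notin\supp m_i$ satisfy $G_i(\theta_i)=g\ne0$ and $\sum_i1/G_i'(\theta_i)+(d-t_\infty)/g^2<0$. Then $\rho=\sum\theta_i-(d-t_\infty)/g$ lies outside $\supp\mu$, and $\omega_i(\rho)=\theta_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:subt}, the sum of the positive functions $\im\omega_i$ vanishes on an interval around $\rho$. So each $\omega_i$ extends by reflection. Its derivative is positive because it preserves the upper half-plane. Then $G_i=G\circ\omega_i^{-1}$ is analytic and real near $\omega_i(\rho)$, which proves the first part.

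For the second part, let $K_i$ be the local inverse of $G_i$ with $K_i(g)=\theta_i$. The function $\sum K_i(w)-(d-t_\infty)/w$ has negative derivative at $w=g$, so it has a local inverse $\tilde G$ near $\rho$. The functions $\tilde\omega_i=K_i\circ\tilde G$ are real on $\R$ with positive derivative. They thus have positive imaginary parts just above $\rho$, and they solve \eqref{eq:fix}. By Lemma \ref{lem:stab}, $\tilde\omega_i=\omega_i$ and $\tilde G=G$.
\end{proof}

The next lemma is the additivity of corrections in the form we need. Small masses lying in gaps are moved by the subordination functions and added exactly.

\begin{lemma}\label{lem:mass}
Let $m_i^{(k)}\to m_i$ be probability measures on $[-K,K]$, let $t_k\to t_\infty$, and put $\mu^{(k)}=\boxplus_{t_k}(m^{(k)}_1,\dots,m^{(k)}_d)$. Let $\rho$ be as in the first part of Lemma \ref{lem:gap} and put $\theta_i=\omega_i(\rho)$. Suppose that the part of $\supp m_i^{(k)}$ in some fixed neighborhood of $\theta_i$ is empty or shrinks to $\theta_i$, and denote its mass by $a_i^{(k)}$.

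Then there is $\eps_0>0$ with the following property. For each $\eps\in(0,\eps_0]$ and all large $k$, the support of $\mu^{(k)}$ avoids $\{\eps\le|x-\rho|\le\eps_0\}$, and
\[
\mu^{(k)}\bigl((\rho-\eps,\rho+\eps)\bigr)=\sum_ia_i^{(k)}.
\]
\end{lemma}
\begin{proof}
Shrink the neighborhoods of the $\theta_i$ to discs disjoint from $\supp m_i$. Choose $\eps_0$ so that on $\{|z-\rho|\le2\eps_0\}$ the function $G$ is analytic and non-zero, and each $\omega_i$ is injective with values in the $i$-th disc.

Let $x$ be real with $0<|x-\rho|\le\eps_0$. Then $\omega_i(x)\ne\theta_i$, so $G_i^{(k)}\to G_i$ uniformly near $\omega_i(x)$. Repeat the local inversion from the proof of Lemma \ref{lem:gap} for the $k$-th model, near $w=G(x)$. In the limit, the two functions being inverted have derivatives $G_i'(\omega_i(x))<0$ and $1/G'(x)<0$. By Rouch\'e's theorem, the inverses for large $k$ exist on fixed discs and converge there. As before, Lemma \ref{lem:stab} identifies the resulting functions with $G^{(k)}$ and $\omega_i^{(k)}$.

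Hence these functions extend to a fixed disc around $x$, are real on $\R$, and converge uniformly to $G$ and $\omega_i$. Compactness gives the claim about the support.

Away from $\R$, the convergence $\omega_i^{(k)}\to\omega_i$ follows from Lemma \ref{lem:stab}, since the $\omega_i$ solve the $k$-th system approximately. So the convergence is uniform on the circle $\Gamma=\{|z-\rho|=\eps\}$. By \eqref{eq:subt},
\[
G^{(k)}\,dz=\sum_iG_i^{(k)}(\omega_i^{(k)})\,d\omega_i^{(k)}+(d-t_k)\frac{dG^{(k)}}{G^{(k)}}.
\]
Integrate over $\Gamma$ and divide by $2\pi\mathrm i$. For large $k$, the curve $G^{(k)}(\Gamma)$ does not wind around $0$. The curve $\omega_i^{(k)}(\Gamma)$ winds once around the mass $a_i^{(k)}$ and around no other mass of $m_i^{(k)}$. This gives the formula.
\end{proof}

\subsection*{Outliers}

Let $\rho\notin\supp\mu$ and $F(\rho)\ne0$. A \emph{defect} will mean a particle if $F(\rho)>0$, and a hole if $F(\rho)<0$.

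\begin{theorem}\label{th:outliers}
Assume \eqref{eq:seq}. Let $\rho\in\R\setminus\supp\mu$ satisfy $G(\rho)\ne0$ and $F(\rho)\ne0$. Suppose that each $\lambda^i$ has exactly $n_i\ge0$ defects in a fixed neighborhood of $\omega_i(\rho)$, and that they converge to this point. Then for every sufficiently small $\eps>0$, with probability tending to $1$, the signature $\nu$ has exactly $n_1+\dots+n_d$ defects in $(\rho-\eps,\rho+\eps)$.
\end{theorem}

We first convert masses into numbers of defects.

\begin{lemma}\label{lem:count}
Let $F$ be analytic and non-zero on $\{|z-\rho|\le2\eps\}$. Let $\kappa$ run over a deterministic sequence of signatures, with $\delta\to0$ and $F_\kappa\to F$ off the real line. Suppose that $\kappa$ has $n$ defects in $(\rho-2\eps,\rho+2\eps)$, where $n$ may vary, and that all of them lie within $o(1)$ of $\rho$. Then
\[
\mu_\kappa\bigl((\rho-\eps,\rho+\eps)\bigr)=\delta\,n\,\bigl(|F(\rho)|+o(1)\bigr).
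\]
\end{lemma}
\begin{proof}
Let $s$ be the sign of $F(\rho)$, and put
\[
\Psi(z)=\prod_{\text{defects }c}\Bigl(\frac{z-\hbar(c-1)}{z-\hbar c}\Bigr)^{s}.
\]
After cancellations its zeros and poles interlace. So its residues all have sign $s$, and their sum is $s\hbar n$. By \eqref{eq:F}, $sF_\kappa=\Psi B$, where $B$ has no zeros or poles in $\{|z-\rho|\le\eps\}$ and is positive on the real diameter.

The function $\log\Psi$ is analytic outside a shrinking interval and vanishes at infinity. Hence, for $x$ near $\rho$,
\[
\log B(x)=\frac1{2\pi\mathrm i}\oint_{|z-\rho|=\eps}\frac{\log(sF_\kappa(z))}{z-x}\,dz .
\]
There are no atoms near the contour, so $F_\kappa\to F$ uniformly on it. Thus $B=|F(\rho)|+o(1)$ at all poles of $\Psi$. The atoms of $\mu_\kappa$ are $\delta/\hbar$ times the residues of $F_\kappa$, and summing them gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:outliers}]
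The limit of $F_{\lambda^i}$ is $\sigma+(1-\sigma)G_i$, which takes the value $F(\rho)$ at $\omega_i(\rho)$. Near this point, the atoms of $\mu_{\lambda^i}$ lie within $\hbar$ of the defects. By Lemma \ref{lem:count} their total mass is $\delta n_i(|F(\rho)|+o(1))$.

Take $\eps$ small, and let $\chi$ be a smooth bump equal to $1$ within distance $\eps/3$ of $\rho$ and supported within distance $2\eps/3$. By Lemma \ref{lem:mass}, the support of $\mu^\boxplus$ near $\rho$ shrinks to $\rho$, and
\[
\int\chi\,d\mu^\boxplus=\delta\,|F(\rho)|\Bigl(\sum_in_i+o(1)\Bigr).
\]
Put $\mathcal M=\delta^{-1}\int\chi\,d\mu_\nu$. By Proposition \ref{prop:three}(a) and (b),
\begin{equation}\label{eq:M}
\E\mathcal M\to|F(\rho)|\sum_in_i,\qquad\E\mathcal M^2=O(1).
\end{equation}

Let $n$ be the number of defects of $\nu$ in $(\rho-2\eps,\rho+2\eps)$. By Theorem \ref{th:frozen}, for each fixed $\eps'>0$ they all lie within $\eps'$ of $\rho$ with probability tending to $1$. Letting $\eps'\to0$ slowly, we obtain events of probability tending to $1$ on which the hypotheses of Lemma \ref{lem:count} hold uniformly. On these events $\mathcal M=n(|F(\rho)|+o(1))$.

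On the same events $n$ equals $f(\nu)=\sum_{\text{defects }c}\chi(\hbar c)$. Moving one particle gives $f(\nu^{+j})-f(\nu)=\pm(\chi(\hbar c_j+\hbar)-\chi(\hbar c_j))$. So Proposition \ref{prop:three}(c) and (a) yield
\[
\Var f(\nu)\le C\,\E\,\mu_\nu\bigl(\{\eps/4\le|x-\rho|\le\eps\}\bigr)\le C\delta^2.
\]
Therefore, with probability tending to $1$, $n$ equals a deterministic integer $n^*$, which a priori varies along the sequence. By the $L^2$ bound in \eqref{eq:M}, events of vanishing probability contribute $o(1)$ to $\E\mathcal M$. Thus $\E\mathcal M=n^*(|F(\rho)|+o(1))+o(1)$, and \eqref{eq:M} forces $n^*=\sum n_i$ eventually.
\end{proof}

\subsection*{The first row}

The last theorem requires no control on the number of outliers.

\begin{theorem}\label{th:row}
Assume \eqref{eq:bounded} and $\delta\to0$. Then $\hbar\nu_1-\max\supp\mu^\boxplus\to0$ in probability. If moreover \eqref{eq:seq} holds and $\hbar\lambda_1^i\to\theta_i$ for every $i$, then both terms converge to
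\[
e=\inf\{x>\max\supp\mu:\ \omega_i(x)>\theta_i\text{ for all }i\}.
\]
\end{theorem}
\begin{proof}
Passing to subsequences, we see that it suffices to prove the second statement. Put $e_0=\max\supp\mu$. On $(e_0,\infty)$ we have $G>0$. By Lemma \ref{lem:gap}, each $\omega_i$ is increasing there and avoids $\supp m_i$. Since $\omega_i(x)\to+\infty$ as $x\to+\infty$, its values exceed $\max\supp m_i$.

\emph{Upper bound.} For $\rho>e$, the measures $\mu_{\lambda^i}$ eventually have no mass near $\omega_i(\rho)$. Lemma \ref{lem:mass} and compactness give $\limsup\max\supp\mu^\boxplus\le e$. For $x\in[e+\eps,dK+1]$ we then have $G^\boxplus(x)\ge t/(2dK+1)$, so $F^\boxplus(x)$ is bounded below by a positive constant. By Theorem \ref{th:frozen}, $\hbar\nu_1\le e+2\eps$ with probability tending to $1$.

\emph{Lower bound.} If $e=e_0$, it follows from the weak convergence of $\mu^\boxplus$ and $\mu_\nu$ to $\mu$. Otherwise, fix $e_0<x<\rho<e$. For some index, say $i=1$, we have $\theta:=\omega_1(\rho)<\theta_1$.

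Choose $b_i\in(\max\supp m_i,\omega_i(\rho))$. Let $\varphi_i(u)=\min(u,b_i)$, except that $\varphi_1(u)=\theta$ for $u\ge\theta$. The images of the $\mu_{\lambda^i}$ under the $\varphi_i$ still converge to the $m_i$. By Lemma \ref{lem:top}, the first image eventually has an atom of mass at least $\delta/(5K)$ at $\theta$. By Lemma \ref{lem:mass}, the free model built from these images has at least this mass near $\rho$.

Since $\varphi_i(u)\le u$, we have $p(\sum\varphi_i(x_i))p\le p(\sum x_i)p$. Spectral distributions with respect to a trace are monotone in the operator order. Hence
\[
\mu^\boxplus\bigl((x,\infty)\bigr)\ge\delta/(5K),
\]
and in particular $\max\supp\mu^\boxplus\to e$.

Now take $\eps>0$ with $x-2\eps>e_0$. Let $\chi\ge0$ be smooth, equal to $0$ below $x-\eps$ and to $1$ above $x$, and put $\mathcal M=\int\chi\,d\mu_\nu$. By Proposition \ref{prop:three}(a) and (b), $\E\mathcal M\ge c\delta$ and $\Var\mathcal M\le C\delta^2$. So
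\[
\mathbb P(\hbar\nu_1>x-\eps)\ge\mathbb P(\mathcal M>0)\ge(\E\mathcal M)^2/\E\mathcal M^2\ge c'>0.
\]
Finally, let $f(\nu)=\psi(\hbar\nu_1)$, where $\psi$ is Lipschitz, equals $0$ below $x-2\eps$ and equals $1$ above $x-\eps$. By Proposition \ref{prop:three}(c),
\[
\Var f\le C\,\E\,\mu_\nu\bigl([x-2\eps-\hbar,\infty)\bigr)\to0 .
\]
Since $f=1$ with probability at least $c'$, we conclude that $f\to1$ in probability. Thus $\mathbb P(\hbar\nu_1>x-2\eps)\to1$, and $x-2\eps$ can be taken arbitrarily close to $e$.
\end{proof}

We close with three examples.

\begin{example}
Take $N=\infty$, $t=1$ and $\hbar=1/n$, and let $\lambda^1,\dots,\lambda^d$ be $n\times n$ squares, with $d\ge2$. Each $m_i$ is the symmetric Bernoulli law on $\{-1,1\}$, so $\mu^\boxplus$ is the Kesten--McKay law. By Theorem \ref{th:row}, a random component of the outer product has first row $(2\sqrt{d-1}+o(1))n$, although rows of length up to $dn$ occur.
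\end{example}

\begin{example}\label{ex:bbp}
Take $\hbar=1/N$, $t=1$ and $d=2$. Let $m_1$ be the semicircle law with mean and variance $\gamma$, and let $\lambda^1_1/N\to\gamma+2\sqrt\gamma$. This is the typical behavior under the one-sided Plancherel measure. Let $\lambda^2=(\lfloor\alpha N\rfloor,0,\dots,0)$.

Then $m_2$ is the unit mass at $0$, $\omega_1(z)=z$ and $\omega_2=1/G$. The inverse of $G$ is $1/g+\gamma+\gamma g$. For $\alpha\le\sqrt\gamma$ we get $\nu_1/N\to\gamma+2\sqrt\gamma$. For $\alpha>\sqrt\gamma$, exactly one particle separates to the right, and it converges to
\[
\alpha+\gamma+\gamma/\alpha.
\]
After a shift of coordinates by $1$, these are the threshold and the position of the atom in the correction measure computed in \cite{BZ}.
\end{example}

\begin{example}
Take $\hbar=1/N$ and $d=1$, which corresponds to uniform lozenge tilings of a trapezoid with an arbitrary top row. Suppose that the top row has one isolated defect at $\theta\notin\supp m_1$, where $G_1(\theta)\notin\{0,-1\}$. By Lemma \ref{lem:gap} and Theorem \ref{th:outliers}, the row at height $t$ has exactly one defect near
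\[
\rho(t)=\theta-\frac{1-t}{G_1(\theta)},\qquad\text{provided that}\quad1-t<\frac{G_1(\theta)^2}{-G_1'(\theta)}.
\]
So the defect travels along a straight line. The condition becomes an equality exactly where this line touches the envelope of all such lines, which is the arctic curve \cite{DM}. This is the picture underlying the Tangent Method \cite{CS}, which was seen at the level of moments for the Aztec diamond in \cite{BZ}.
\end{example}

\end{document}
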